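\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Nrd}{\operatorname{Nrd}}
\def\qed{\hfill$\Box$\medskip}
\begin{document}

\begin{Large}
\centerline{\bf Eight positive integers with given sum}
\centerline{\bf and given sum of cubes}
\end{Large}
\vspace*{2ex}
\centerline{Claude. Autonomous unpublished manuscript}
\vspace*{4ex}

\begin{quote}
{\bf Abstract.} The circle method needs ten variables to prescribe both the sum and the sum of the cubes of positive integers. We prove that eight suffice, and that in eight variables the system obeys a local--global principle with approximation.
\end{quote}

{\large\bf 1 Introduction}

Cauchy deduced Fermat's polygonal number theorem from the following lemma (see \cite{Nathanson}):

{\it If $n$ and $N$ are odd positive integers with $n^2<4N$ and $3N<n^2+2n+4$, then there are four nonnegative integers with sum $n$ whose squares have sum~$N$.}

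Kamke \cite{Kamke}, answering a question of Hilbert, showed that sums of higher powers can also be prescribed simultaneously if enough variables are allowed. The question is then how many are needed. The cubic counterpart of Cauchy's system is
\begin{equation}
x_1+\cdots+x_s=n,\qquad x_1^3+\cdots+x_s^3=N. \label{sys}
\end{equation}
A solution in positive integers requires $N\equiv n \bmod 6$ and $n^3/s^2\le N\le n^3$.

The circle method approaches (\ref{sys}) through the moments of the Weyl sum $\sum_{x\le X}e(\alpha x^3+\beta x)$. Hua's bound for the tenth moment \cite{Hua} is enough for $s=11$. Br\"udern and Robert \cite{BR} reached $s=10$, and Wooley \cite{Wooley} obtained a power saving there, together with an essentially sharp ninth moment.\footnote{The Diophantine theorems of \cite{BR,Wooley} are stated for general coefficients and right-hand sides zero, but their minor arc estimates do not depend on the right-hand sides.} The conjectured bound $X^{4+\epsilon}$ for the eighth moment remains open; see \cite{LW} for recent progress on its weighted form. That bound would give $s=9$. At $s=8$ one meets the square-root barrier: even square-root cancellation on the minor arcs leaves an error as large as the expected main term, which has order $n^4$.

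We solve the existence problem at this barrier. From now on $s=8$.

\medskip
{\bf Theorem 1.} {\em For each $\delta>0$ there is an $n_0$ with the following property. If $n>n_0$, $N\equiv n\bmod 6$, and
$$(1/64+\delta)\,n^3\le N\le(1-\delta)\,n^3,$$
then there are eight positive integers with sum $n$ whose cubes have sum~$N$.}
\medskip

The relative sizes and the residue classes of the variables can be prescribed as well.

\medskip
{\bf Theorem 2.} {\em For each $\delta>0$ and each integer $q\ge1$ there is an $n_0$ with the following property. Let $n>n_0$ and $N$ be integers. Suppose that {\rm(\ref{sys})} has a solution $\xi^{(p)}\in\Z_p^8$ for every prime $p$, and a solution $\xi\in\R^8$ with
$$\min_i\xi_i\ge\delta n,\qquad \max_i\xi_i-\min_i\xi_i\ge\delta n.$$
Then it has a solution $x$ in positive integers such that $|x_i-\xi_i|<\delta n$ for all $i$ and $x\equiv\xi^{(p)}\bmod q\Z_p$ for all $p$.}
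\medskip

Any rational cubic polynomial is a constant times $(kx+l)^3$ plus a linear polynomial, for suitable integers $k,l$. By confining the variables to the class $l\bmod k$, Theorem~2 therefore also treats the system in which $x^3$ is replaced by any such polynomial.

We use one result that is not classical, the quasi-Riemann hypothesis proved in the recent preprint \cite{QRH} (see also \cite[Corollary 14.1]{Liu}):
\begin{equation}
\mbox{\em no Dirichlet $L$-function has a zero with real part greater than $7/8$.} \label{qrh}
\end{equation}
It enters only in Lemma~3, and any fixed constant less than $1$ would serve in place of $7/8$.

The reduction of three pairs of cubes to a ternary quadratic form belongs to the proofs of the seven cube theorem by Linnik \cite{Linnik} and Watson \cite{Watson}. We use it with general coefficients, as do Boklan and Elkies \cite[Lemma~1]{BE} and Brady \cite{Brady}. In those papers a seventh variable solves a cubic congruence. Here a fourth pair solves the linear equation and a quadratic congruence, whose root must moreover lie in a short interval. We arrange this by constructing a modulus for which the roots are almost equally spaced. That many prime factors tend to spread out the roots of a congruence is the principle behind a theorem of Hooley \cite{Hooley}. Our congruence varies with $n$ and $N$, and we position its roots explicitly.

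Section 2 gives the identity. Section 3 states the result on roots (Proposition~1), deduces Theorem~1, and proves an approximation result for ternary forms. In Section~4 we make the local choices that yield Theorem~2. Section~5 constructs the modulus.

\vspace*{2ex}
{\large\bf 2 An eight cube identity}

For positive integers $c_1,c_2,c_3$ put
$$K=\sum_{i=1}^3c_i,\qquad C=\sum_{i=1}^3c_i^3,\qquad Q(z)=\sum_{i=1}^3c_iz_i^2.$$
Given $n,m,d$ and $z=(z_1,z_2,z_3)$, write $t=n-Km$, and let $x(n;m,d,z)$ be the point with the eight coordinates
$$\frac{c_1m\pm z_1}2,\quad \frac{c_2m\pm z_2}2,\quad \frac{c_3m\pm z_3}2,\quad \frac{t\pm d}2 .$$
Finally set
$$F=F(n,N;m,d)=4N-Cm^3-t^3-3td^2 .$$
Note that $F(n,N;m,d)=n^3F(1,N/n^3;m/n,d/n)$.

\medskip
{\bf Lemma 1.} {\em The point $x(n;m,d,z)$ solves {\rm(\ref{sys})} if and only if $3mQ(z)=F$. For integers $n,N,m,d$ we have $m\mid F$ if and only if}
\begin{equation}
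3nd^2\equiv 4N-n^3 \bmod m. \label{cong}
\end{equation}

{\em Proof}\/: The coordinates add up to $Km+t=n$. Two numbers with sum $a$ and difference $b$ have cubes adding up to $(a^3+3ab^2)/4$. Hence four times the sum of all eight cubes is $Cm^3+3mQ(z)+t^3+3td^2$. The last assertion holds because $t\equiv n\bmod m$. \qed

{\bf Corollary.} {\em Take $c_1=c_2=c_3=1$, and let $N\equiv n\bmod 6$. Suppose that integers $m>0$ and $d$ satisfy {\rm(\ref{cong})} and
$$m\equiv1\bmod 6,\qquad d\equiv n-1\bmod 2,\qquad |d|<n-3m,\qquad 0<F<3m^3.$$
Then {\rm(\ref{sys})} has a solution in positive integers.}

{\em Proof}\/: The numbers $x_7,x_8=(t\pm d)/2$ are positive integers, and
$$N-x_7^3-x_8^3\equiv n-t\equiv3\bmod 6.$$
Since $m$ divides $F=4(N-x_7^3-x_8^3)-3m^3$, we have $N-x_7^3-x_8^3=3mu$ with $u$ odd. So $F/(3m)=4u-m^2$ is congruent to $3 \bmod 8$ and lies strictly between $0$ and $m^2$. By Gauss's theorem it is the sum of three odd squares $z_i^2$, and necessarily $|z_i|<m$. Now apply Lemma~1. \qed

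\vspace*{1ex}
{\large\bf 3 Strategy}

We must solve (\ref{cong}) with $m$ and $d$ of order $n$, and then represent $F/(3m)$ by~$Q$. Positivity restricts $m/n$ and $d/n$ to intervals that may be short, and the local conditions restrict $m$ and $d$ to residue classes. A prime modulus gives at most two roots, which need not lie where we want them. The next result, proved in Section~5, meets all these demands at once.

\medskip
{\bf Proposition 1.} {\em Fix real numbers $\mu>0$, $\theta$, $\epsilon>0$ and integers $h\ge1$, $r$, $w$ with $\gcd(w,h)=1$. For all sufficiently large integers $n$, and all integers $N$ with $|N|\le n^3$, the congruence {\rm(\ref{cong})} has a solution in integers $m>0$ and $d$ with}
$$|m/n-\mu|<\epsilon,\qquad |d/n-\theta|<\epsilon,\qquad m\equiv w^2\bmod h,\qquad d\equiv r\bmod h .$$

{\em Proof of Theorem 1}\/: Take $c_1=c_2=c_3=1$. On the connected region $\mu>0$, $|\theta|<1-3\mu$, $0<\lambda<1$, consider the function
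$$\tfrac14\left(3(1+\lambda)\mu^3+(1-3\mu)^3+3(1-3\mu)\theta^2\right).$$
It tends to $1/64$ as $(\mu,\theta,\lambda)\to(1/4,0,0)$ and to $1$ as $(\mu,\theta,\lambda)\to(0,1,0)$. Thus for each $\rho\in(1/64,1)$ there are $\mu,\theta$ with
$$\mu>0,\qquad |\theta|<1-3\mu,\qquad 0<F(1,\rho;\mu,\theta)<3\mu^3 .$$
For some $\epsilon>0$ these inequalities persist when each of $\rho,\mu,\theta$ moves by less than $\epsilon$. Apply Proposition~1 with $h=6$, $w=1$ and each of the six classes $r$. The Corollary then gives the conclusion for all large $n$ with $|N/n^3-\rho|<\epsilon$. Finitely many such intervals cover $[1/64+\delta,\,1-\delta]$. \qed

For Theorem 2 we need arbitrary $c_i$, and control of the vector $z$. We obtain both by making $F$ divisible by a high power of one prime. This use of strong approximation is standard (compare \cite{HKK}); an odd exponent removes the spinor obstruction peculiar to ternary forms. We write $\Q_\infty=\R$.

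\medskip
{\bf Proposition 2.} {\em Let $S$ be a finite set of primes containing those that divide $2c_1c_2c_3$, and let $\ell\notin S$ be prime. For each $v\in S\cup\{\infty\}$ let $U_v$ be a neighborhood of a vector $y_v\in\Q_v^3$ with $Q(y_v)\ne0$. Then there are an integer $e\ge1$ and neighborhoods $V_v$ of $Q(y_v)$ with the following property. If $P>0$ is real and $R$ is an integer with
$$\operatorname{ord}_\ell R=e,\qquad R/P^2\in V_\infty,\qquad R\in V_p\quad(p\in S),$$
then $R=Q(z)$ for some $z\in\Q^3$ that is integral at all primes outside $S$ and satisfies $z/P\in U_\infty$ and $z\in U_p$ for $p\in S$.}

{\em Proof}\/: Put $\Delta=c_1c_2c_3$. Let $B$ be the definite quaternion algebra over $\Q$ with $i^2=-c_2c_3$, $j^2=-c_1c_3$ and $ij=-ji$. Identify a vector $z$ with the pure quaternion $c_1z_1i+c_2z_2j+z_3ij$, so that $z^2=-\Delta Q(z)$. For $p\notin S$ we identify the order $\Z_p[i,j]$ with $M_2(\Z_p)$. Then $\Z_p^3$ becomes the set of integral matrices of trace zero.

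Let $G$ be the group of elements of reduced norm~$1$. For $v\in S\cup\{\infty\}$ choose open neighborhoods $W_v$ of $1$ in $G(\Q_v)$ and $\Lambda_v$ of $1$ in $\Q_v^\times$ such that
$$\lambda\, u^{-1}y_vu\in U_v\qquad(\lambda\in\Lambda_v,\ u\in W_v).$$
Set $V_v=\{\lambda^2Q(y_v):\lambda\in\Lambda_v\}$. For $p\notin S\cup\{\ell\}$ put $W_p=SL_2(\Z_p)$, and for $k\ge0$ put
$$W^{(k)}=\Bigl(SL_2(\Q_\ell)\cap\ell^{-k}M_2(\Z_\ell)\Bigr)\times\prod_{v\ne\ell}W_v\subset G(\A).$$
By strong approximation $G(\Q_\ell)G(\Q)$ is dense in $G(\A)$, and since $G$ is anisotropic over $\Q$ the quotient $G(\A)/G(\Q)$ is compact \cite[Theorems 7.12 and 5.5]{PR}. The increasing open sets $W^{(k)}G(\Q)$ therefore cover $G(\A)$, and one of them equals $G(\A)$. Fix such a $k$ and let $e=4k+1$.

Now let $R$ and $P$ be as in the statement. At every place we choose $z_v$ with $Q(z_v)=R$. We take $z_\infty=P\lambda_\infty y_\infty$ and $z_p=\lambda_py_p$ for $p\in S$, with suitable $\lambda_v\in\Lambda_v$. Elsewhere we take
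$$z_\ell=\ell^{2k}\begin{pmatrix}0&1\\-\Delta R/\ell^{4k}&0\end{pmatrix},\qquad
z_p=\begin{pmatrix}0&1\\-\Delta R&0\end{pmatrix}\quad(p\notin S\cup\{\ell\}).$$
By the Hasse--Minkowski theorem $R=Q(z')$ for some $z'\in\Q^3$. At each $p\notin S\cup\{\ell\}$ where $z'$ is integral, replace $z_p$ by $z'$. Pure quaternions with the same nonzero square are conjugate. Hence $z_v=g_vz'g_v^{-1}$ for some idele $g=(g_v)$ of $B$, with $g_v=1$ for almost all $v$.

The field $E=\Q(z')\cong\Q(\sqrt{-\Delta R})$ is ramified at $\ell$, because $e$ is odd. By class field theory $\Q^\times\Nrd(\A_E^\times)$ has index $2$ in $\A^\times$, and a nonsquare unit $a\in\Z_\ell^\times$ represents the other coset. If $\Nrd(g)$ lies in that other coset, multiply $g_\ell$ on the left by $\operatorname{diag}(a,1)$ and conjugate $z_\ell$ accordingly. This keeps $z_\ell$ in $\ell^{2k}M_2(\Z_\ell)$.

Since $\A_E^\times$ commutes with $z'$, we may now multiply $g$ on the right by an element of $\A_E^\times$ to make $\Nrd(g)$ rational. It is positive because $B$ is definite, so by Hasse--Minkowski it equals $\Nrd(b)$ for some $b\in B^\times$. Then $gb^{-1}\in G(\A)$, and we can write $gb^{-1}=u\gamma$ with $u\in W^{(k)}$ and $\gamma\in G(\Q)$.

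The rational vector $z=(\gamma b)z'(\gamma b)^{-1}$ has $Q(z)=R$ and equals $u_v^{-1}z_vu_v$ at every place $v$. It therefore satisfies the required conditions at all $v\ne\ell$. It is also integral at $\ell$, because $u_\ell$ and $u_\ell^{-1}$ both lie in $\ell^{-k}M_2(\Z_\ell)$. \qed

\vspace*{1ex}
{\large\bf 4 Choices and analysis}

We use the coordinates $s_i=x_{2i-1}+x_{2i}$ and $d_i=x_{2i-1}-x_{2i}$ for $1\le i\le4$. Then (\ref{sys}) reads
\begin{equation}
s_4=n-s_1-s_2-s_3,\qquad \sum_{i=1}^4(s_i^3+3s_id_i^2)=4N. \label{pairs}
\end{equation}
We first move local solutions into general position.

\medskip
{\bf Lemma 2.} {\em Let $n,N\in\Q_v$, and let $\eta\in\Q_v^8$ solve {\rm(\ref{sys})}. If $v=\infty$, assume that the coordinates of $\eta$ are positive and not all equal. Then every neighborhood of $\eta$ contains a solution with}
\begin{equation}
s_1s_2s_3s_4d_4\,(s_1d_1^2+s_2d_2^2+s_3d_3^2)\ne0. \label{gen}
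\end{equation}

{\em Proof}\/: A solution is singular exactly when all its coordinates have the same square. Suppose that $\eta$ is singular, so that $v$ is finite. If two coordinates of $\eta$ have sum zero, adding a small $u\ne0$ to one and subtracting it from the other gives a nonsingular solution.

Otherwise all the coordinates equal some $a\ne0$. Substitute $x_i=a+uy_i$ with $\sum y_i=0$. It is enough to solve
$$3a\sum y_i^2+u\sum y_i^3=0.$$
At $u=0$ the left side is a nondegenerate quadratic form in seven variables over $\Q_v$, so it has a nonsingular zero. By the implicit function theorem this zero persists for small $u\ne0$, giving nonsingular solutions of (\ref{sys}) near $\eta$.

We may thus assume that $\eta$ is nonsingular. After eliminating $s_4$, the cubic equation in (\ref{pairs}) is absolutely irreducible: as a polynomial in the $d_i$ it is a quadric of rank at least $4$, and its coefficients have no common factor. So the solutions near $\eta$ are Zariski dense in this hypersurface. The cubic involves $d_4$, and hence divides none of the factors in (\ref{gen}). \qed

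{\em Proof of Theorem 2}\/: Suppose that the theorem fails for some $\delta$ and $q$, and take a sequence of counterexamples with $n\to\infty$. Each has $0<N\le n^3$. Passing to a subsequence, we may assume that $\xi/n\to\eta_\infty$ in $\R^8$ and that $\xi^{(p)}\to\eta_p$ in $\Z_p^8$ for every $p$. Then $(1,N/n^3)$ has a real limit $(n_\infty,N_\infty)$, and $(n,N)$ has a limit $(n_p,N_p)$ in each $\Z_p^2$. The point $\eta_v$ solves (\ref{sys}) with right-hand sides $(n_v,N_v)$.

Let $S_0$ be the set of primes dividing $6q$. Call a point {\em good at} $p\in S_0$ if it lies in $\eta_p+q\Z_p^8$, and {\em good at} $\infty$ if each coordinate differs from that of $\eta_\infty$ by less than $\delta/2$. These are open conditions. To reach a contradiction it suffices to find, for all late terms of the sequence, an integer solution $x$ that is good at each $p\in S_0$ and such that $x/n$ is good at $\infty$.

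\medskip
{\em The coefficients.} For each $v\in S_0\cup\{\infty\}$, Lemma~2 gives a good solution $(s_{i,v},d_{i,v})$ with right-hand sides $(n_v,N_v)$ that satisfies (\ref{gen}). Since $s_4d_4\ne0$, any sufficiently small change in $s_1,s_2,s_3$ can be compensated in (\ref{pairs}) by small changes in $s_4$ and $d_4$. In particular we may assume that the three numbers
$$\kappa_i=(s_{1,\infty}+s_{2,\infty}+s_{3,\infty})/s_{i,\infty}\qquad(i=1,2,3)$$
are irrational. The $s_{i,\infty}$ are positive.

Put $a_i=\prod_{p\in S_0}p^{\operatorname{ord}_p s_{i,p}}$, and let $T$ be large. By the prime number theorem for arithmetic progressions there are distinct primes $\pi_1,\pi_2,\pi_3\notin S_0$ such that $c_i=a_i\pi_i$ is as close as we wish to $s_{i,p}$ for each $p\in S_0$, while $c_i/T$ is as close as we wish to $s_{i,\infty}$. Then $K/\pi_i$ is close to the irrational number $a_i\kappa_i$, so we may assume that $\pi_i\nmid K$. Fix these $c_i$ and $T$.

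Set $m_\infty=1/T$, and $m_p=1$ for $p\in S_0$. Replace $s_{i,v}$ by $c_im_v$ for $i\le3$, compensating as above. For each $v\in S_0\cup\{\infty\}$ we obtain a good solution of the form $x(n_v;m_v,d_v,y_v)$. By Lemma~1 and (\ref{gen}),
\begin{equation}
F(n_v,N_v;m_v,d_v)=3m_vQ(y_v)\ne0. \label{local}
\end{equation}
For $p\in S_0$ we have $d_p\in\Z_p$ and $y_p\in\Z_p^3$, since good points are integral.

\medskip
{\em The primes $\pi_i$.} Let $p=\pi_i$. As $p\nmid6K$, we can choose $m_p\in\{1,4\}$ so that $n_p-Km_p$ is a unit. We can then choose $d_p\in\{0,1\}$ so that $F(n_p,N_p;m_p,d_p)$ is a unit. Two coefficients of $Q$ are units at the odd prime $p$, so $Q$ represents every unit over $\Z_p$. Hence (\ref{local}) holds for some $y_p\in\Z_p^3$. Put $S=S_0\cup\{\pi_1,\pi_2,\pi_3\}$.

For $v\in S\cup\{\infty\}$ choose a neighborhood $U_v$ of $y_v$, with $U_p\subset\Z_p^3$ for $p\in S$. For $v\in S_0\cup\{\infty\}$ take it so small that $x(n';m',d',z)$ is good whenever $z\in U_v$ and $(n',m',d')$ lies in a suitable fixed neighborhood $O_v$ of $(n_v,m_v,d_v)$.

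\medskip
{\em The prime $\ell$.} Since $C<K^3$, there is a prime $\ell>100$ outside $S$ modulo which $3K(C-K^3)$ is a nonzero square. Proposition~2 now provides an exponent $e$ and neighborhoods $V_v$. We shrink these so that $V_p\subset\Z_p$.

The polynomial
$$f(w)=3(n_\ell-Kw^2)\left(4N_\ell-Cw^6-(n_\ell-Kw^2)^3\right)$$
has degree $8$ and leading coefficient $3K(C-K^3)$. So modulo $\ell$ it is either a square, or not a constant multiple of a square. In the second case Weil's bound gives $\bigl|\sum_{w\bmod\ell}\bigl(\frac{f(w)}{\ell}\bigr)\bigr|\le7\sqrt\ell$. In both cases $f(w)$ is a nonzero square for at least $(\ell-8-7\sqrt\ell)/2>1$ residues $w$.

Choose such a $w$ prime to $\ell$, and put $m_\ell=w^2$. Then $F(n_\ell,N_\ell;m_\ell,d)$, as a polynomial in $d$, has a simple root modulo $\ell$. By Hensel's lemma there is a $d_\ell\in\Z_\ell$ with
\begin{equation}
F(n_\ell,N_\ell;m_\ell,d_\ell)=\ell^e. \label{ell}
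\end{equation}

\medskip
{\em The integer solution.} All our choices so far are independent of the term of the sequence. Let $h$ be a high power of $\ell\prod_{p\in S}p$, and let $\epsilon>0$ be small. For every $p\mid h$ the number $m_p$ is the square of a unit. By the Chinese remainder theorem and Proposition~1, for all late terms there are integers $m,d$ satisfying (\ref{cong}) and
$$|m/n-m_\infty|<\epsilon,\qquad |d/n-d_\infty|<\epsilon,\qquad (m,d)\equiv(m_p,d_p)\bmod h\Z_p\quad(p\mid h).$$
Put $R=F(n,N;m,d)/(3m)$. If $h$ and $\epsilon$ were suitably fixed, then (\ref{local}), (\ref{ell}) and continuity show that for all late terms
$$R/n^2\in V_\infty,\qquad R\in V_p\quad(p\in S),\qquad \operatorname{ord}_\ell R=e,$$
and also that $(1,m/n,d/n)\in O_\infty$ and $(n,m,d)\in O_p$ for $p\in S_0$.

By Lemma~1, $3R$ is an integer. As $R\in V_3\subset\Z_3$, so is $R$. Proposition~2 with $P=n$ gives $z\in\Z^3$ with $Q(z)=R$, $z/n\in U_\infty$, and $z\in U_p$ for $p\in S$. By Lemma~1 again, $x=x(n;m,d,z)\in\frac12\Z^8$ solves (\ref{sys}). It is good at every $p\in S_0$, and $x/n$ is good at $\infty$. Being good at $2$, it lies in $\Z^8$. This is the required contradiction. \qed

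\vspace*{1ex}
{\large\bf 5 Conclusion}

Only Proposition 1 is left to prove. The primes that make up the modulus come from the following consequence of (\ref{qrh}).

\medskip
{\bf Lemma 3.} {\em Let $\chi$ be a real Dirichlet character modulo $D$, let $H\ge1$, and let $a$ be an integer prime to $H$ with $\chi(a)=1$. There is a positive integer $I\le2H$ such that for all $X\ge2$
$$\sum_{\substack{p\le X,\ \chi(p)=1\\ p\equiv a\bmod H}}\log p=\frac XI+O\left(X^{7/8}\log^2(DHX)\right),$$
with an absolute implied constant.}

{\em Proof}\/: By (\ref{qrh}) and the functional equation, all nontrivial zeros of primitive Dirichlet $L$-functions have real part in $[1/8,7/8]$. The explicit formula \cite[Chapters 17 and 19]{Davenport} then shows that for every character $\psi$ modulo $DH$ the sum $\sum_{p\le X}\psi(p)\log p$ is $O(X^{7/8}\log^2(DHX))$, apart from a main term $X$ when $\psi$ is principal. The conditions on $p$ define a coset of a subgroup of $(\Z/DH\Z)^\times$ of index $I\le2H$. Detect this coset with the $I$ characters trivial on that subgroup. \qed

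{\em Proof of Proposition 1}\/: We may assume that $\epsilon<\mu$. If $4N=n^3$, take $m=u^2$ with $u\equiv w\bmod h$ and $|u-\sqrt{\mu n}\,|\le h$. Every multiple $d$ of $u$ satisfies (\ref{cong}). Those congruent to $r\bmod h$ form a progression of difference $hu=O(\sqrt n)$, so one of them is within $\epsilon n$ of $\theta n$.

Now suppose that $4N\ne n^3$. Let $\chi$ be the Kronecker symbol attached to $12n(4N-n^3)$. It is a real character modulo $D=12n|4N-n^3|\le60n^4$. If $\chi(p)=1$, then $p\nmid D$, and the congruence $3nd^2\equiv4N-n^3\bmod p$ has two distinct roots, negatives of each other.

Fix $k\ge1$ with $2^{2-k}h\mu<\epsilon$, and put $Y=n^{1/(20k)}$. Lemma~3 with $a=1$ shows that for large $n$ there are distinct primes $p_1,\ldots,p_k\in(Y,2Y]$ with $p_j\equiv1\bmod h$ and $\chi(p_j)=1$. Let $\pm\nu_j$ be the roots modulo $p_j$, and put
$$\Pi=p_1\cdots p_k\le2^kn^{1/20},\qquad b_j=\lceil p_j/2^j\rceil .$$
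Note that $0<b_j<p_j$.

We claim that there is a prime $p_0$ with $\chi(p_0)=1$ and $|p_0\Pi/n-\mu|<\epsilon$ such that
\begin{equation}
p_0\equiv w^2\bmod h,\qquad b_jh\,(\Pi/p_j)\,p_0\equiv2\nu_j\bmod p_j\quad(1\le j\le k). \label{p0}
\end{equation}
These congruences define an invertible class modulo $H=h\Pi$. Choose $w'\equiv w\bmod h$ prime to $D$. Since $\Pi$ is prime to $hD$, the class contains an integer $a\equiv w'^2\bmod hD$, and then $\chi(a)=1$. So Lemma~3 applies. On the interval of length $\epsilon n/\Pi$ centered at $\mu n/\Pi$, its main term is at least $\epsilon n/(2h\Pi^2)\gg n^{9/10}$, while its error term is $O(n^{7/8}\log^2n)$. This proves the claim.

Take $m=p_0\Pi$. It has the required size, and $m\equiv w^2\bmod h$. Let $\pm\nu_0$ be the roots modulo $p_0$, put $L=hm$, and choose $d_0$ with
$$d_0\equiv r\bmod h,\qquad d_0\equiv-\nu_j\bmod p_j\quad(0\le j\le k).$$
By (\ref{p0}), adding $b_jL/p_j$ to $d_0$ changes the root $-\nu_j$ into $\nu_j$ modulo $p_j$, and changes nothing modulo $L/p_j$. Hence every number
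$$d=d_0+L\Bigl(u+\sum_{j\in J}\frac{b_j}{p_j}\Bigr),\qquad u\in\Z,\quad J\subset\{1,\ldots,k\},$$
satisfies (\ref{cong}) and is congruent to $r\bmod h$.

The numbers $u+\sum_{j\in J}2^{-j}$ run over all multiples of $2^{-k}$, and $|b_j/p_j-2^{-j}|<1/Y$. For large $n$ we have $k/Y<2^{-k}$, so one of our numbers $d$ satisfies
$$|d-\theta n|\le(2^{-k}+k/Y)\,L<2^{1-k}\cdot2h\mu n<\epsilon n .$$
This proves Proposition 1, and with it both theorems. \qed

{\em Remark}\/: We obtain no asymptotic formula, and we do not determine the least number of variables for which the analogue of Theorem~1 holds. That number is at least five. Indeed, four integers whose cubes add up to $N\equiv4\bmod9$ are all congruent to $1\bmod3$. They then satisfy $x_i^3\equiv3x_i-2\bmod27$, which forces the extra condition $N\equiv3n-8\bmod27$.

\end{document}
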